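\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\PP}{\mathbf P}
\newcommand{\A}{\mathbf A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\wt}{\widetilde}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[Quartic threefolds]{Quartic threefolds: stable birational solidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A very general complex quartic threefold is not stably birational to any threefold which is a conic bundle or a del Pezzo fibration. It is not even a retract of the product of such a threefold with an affine space. The proof specializes $R$-equivalence to characteristic $2$. It gives explicit smooth examples defined over $\Q$.
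\end{abstract}

\maketitle

\section*{Introduction}

Consider a smooth threefold $X$ of degree four in $\PP^4_\C$. The method of Iskovskikh and Manin \cite{IM} proves more than the irrationality of $X$. It shows that $X$ is birational neither to a conic bundle nor to a del Pezzo fibration (see \cite{Co}). In the terminology of \cite{AO}, the variety $X$ is birationally \emph{solid}.

That method gives no information on products of $X$ with a projective space. For rationally connected threefolds, stable birational equivalence is strictly coarser than birational equivalence \cite{BCSS}, and there are even stably rational smooth cubic threefolds \cite{TZ}.

Extending the specialization method of Voisin \cite{V15}, Colliot-Th\'el\`ene and Pirutka \cite{CTP} proved that a very general quartic threefold is not universally $CH_0$-trivial. It is therefore not retract rational, and not stably birational to $\PP^3$. After work of Totaro \cite{To}, Schreieder \cite{Sch} and others, this is now known for very general hypersurfaces of degree at least $4$ in every dimension (Hotchkiss \cite{Ho}; B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ}).

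One can then ask which threefolds are stably birational to a very general quartic $X$. Shinder \cite{Sh} showed that a second very general quartic is not. Voisin \cite{V26} recently proved that a smooth quartic stably birational to $X$ is isomorphic to $X$, and that every smooth projective variety stably birational to $X$ has $b_3\geq 60$. Conic bundles and del Pezzo fibrations escape these results. Their third Betti numbers are unbounded, and many of them are not universally $CH_0$-trivial. Indeed the special fibre used in \cite{CTP}, which is birational to an Artin--Mumford threefold \cite{AM}, is birational to a conic bundle.

Here we prove that solidity persists under stable equivalence (Theorem \ref{quartics}):

\medskip
\emph{A very general quartic $X\subset\PP^4_\C$ is not stably birational to any threefold $Y$ fibred in rational curves or in rational surfaces. More precisely, $X$ is not a retract of $Y\times\A^n$ for any such $Y$ and any $n$.}
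\medskip

No condition of generality, or on the singularities, is imposed on $Y$. The case $Y=\PP^3$ is the retract irrationality proved in \cite{CTP}. The conclusion also holds for all quartics with integer coefficients in one congruence class modulo $4$ (Theorem \ref{overQ}), for instance for the smooth quartic
\begin{equation}\label{example}
2\sum_{i\in\Z/5}x_i^3x_{i+1}=3\Bigl(\sum_{i\in\Z/5}x_ix_{i+2}\Bigr)^2. \tag{$*$}
\end{equation}

We use Mori's degeneration \cite{Mo} of $X$ to an inseparable double cover $Z$ of a quadric in characteristic $2$. Koll\'ar \cite{K95} constructed regular $2$-forms on a desingularization of $Z$. Totaro \cite{To} uses the existence of one such form. We use their ratios, which generate the function field of the quadric; Chen, Ji and Stapleton \cite{CJS} exploit this feature to study birational automorphisms. In place of zero-cycles we specialize $R$-equivalence, a possibility noted in \cite[Remarque 1.19]{CTP} and used in \cite{CT}. The outcome (\S 1) is that every threefold $Y$ stably birational to $X$ carries a valuation whose residue field is exactly the function field of $Z$.

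Nothing is known about the position of this valuation with respect to a fibration of $Y$. In \S 2 we bound the residue fields which can occur for conics and for del Pezzo surfaces of degree $1$. In \S 3 we show that the function field of $Z$ is not among them. The application to quartics is made in \S 4. The resolution of $Z$ is recalled in Appendix A, and the computation behind \eqref{example} is in Appendix B.

The strongest statement one could hope for is that every threefold stably birational to $X$ is birational to $X$. We do not prove this. Our theorem reduces the question to terminal Fano threefolds of Picard number one, which form a bounded family. Combined with \cite{V26}, it shows that the only smooth Mori fibre spaces left to consider are special sextic double solids (Corollary \ref{mfs}). Remark \ref{sextic} explains why our degeneration does not exclude these.

\bigskip

Varieties are integral. Let $K$ be an infinite field. A $K$-variety $X$ is a \emph{retract} of a $K$-variety $W$ if there are non-empty open sets $U\subset X$, $V\subset W$ and morphisms $U\to V\to X$ whose composite is the inclusion. We call $X$ a \emph{stable retract} of $Y$ if it is a retract of $Y\times\A^n$ for some $n$. This is the case when $X$ and $Y$ are stably birational. A retract rational variety is a stable retract of $\PP^3$.

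A threefold over an algebraically closed field is \emph{rationally fibred} if one of its birational models has a dominant morphism to a curve or a surface whose geometric generic fibre is a rational variety.

Throughout, $k$ is an algebraic closure of $\F_2$.

\section{Differential forms and specialization of $R$-equivalence}

Let $q,G\in k[x_0,\dots,x_4]$ be forms of degrees $2$ and $4$, and assume that the quadric $Q=\{q=0\}\subset \PP^4_k$ is smooth. In characteristic $2$, a section of the square of a line bundle has a well-defined differential. In particular we have $dG\in H^0(Q,\Omega^1_Q(4))$.

\begin{defi}\label{admissible}
The pair $(q,G)$ is \emph{admissible} if the following conditions hold.

(a) The section $dG$ has finitely many zeros, and it vanishes to order exactly one at each of them.

(b) If $\Pi\subset\PP^4_k$ is a plane such that $\Pi\cap Q$ is a double line $2\Lambda$, there is a point $p\in\Lambda$ at which $dG$ does not vanish on $T_p\Pi\subset T_pQ$.
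\end{defi}

For given $q$, a general $G$ is admissible (Lemma \ref{general}). We fix an admissible pair. Let $Z\subset\PP(1,1,1,1,1,2)$ be the threefold
$$q=0,\qquad z^2=G.$$
Put $E=k(Z)$, $E_0=k(Q)$ and $\xi_i=x_i/x_0\in E_0$. The extension $E/E_0$ is purely inseparable of degree $2$, and $E_0$ is the kernel of the derivation $\partial/\partial z$ of $E$.

The next statement is due to Koll\'ar \cite{K95}. We give a proof under hypothesis (a) in Appendix A.

\begin{prop}\label{forms}
There are non-zero forms $\eta_0,\dots,\eta_4\in\Omega^2_{E/k}$ such that:

(i) $\eta_i=\xi_i\eta_0$;

(ii) the $\eta_i$ lie in the image of $\Omega^2_{E_0/k}$;

(iii) the $\eta_i$ are regular on a smooth projective model $Z'$ of $Z$.
\end{prop}

Since $Z'$ is proper, the $\eta_i$ are regular at every discrete valuation of $E/k$. We shall also use that, for any field $m$ containing $k$,
\begin{equation}\label{P1}
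H^0\bigl(\PP^1_m,\Omega^2_{\PP^1_m/k}\bigr)=\Omega^2_{m/k}.
\end{equation}
Indeed the sheaf in question is $(\Omega^2_{m/k}\otimes\OO)\oplus(\Omega^1_{m/k}\otimes\OO(-2))$.

On the rational points of a proper scheme over a field $m$, $R$-equivalence is the equivalence relation generated by $c(0)\sim c(1)$, where $c$ runs through the $m$-morphisms from $\PP^1_m$ to the scheme.

\begin{lem}\label{isolated}
Let $X_0$ be a proper $k$-variety with function field $E$. Its generic point $\delta_0\in X_0(E)$ is $R$-equivalent to no other point of $X_0(E)$.
\end{lem}

\begin{proof}
Let $c:\PP^1_E\to X_0$ be a $k$-morphism with $c(0)=\delta_0$. We must show that $c$ is constant. It is dominant, so it defines an embedding $c^*:E\to E(t)$ and a morphism $c':\PP^1_E\to Z'$. The point $c'(0)$ is the generic point of $Z'$. By \eqref{P1}, the form $c'^*\eta_i$ lies in $\Omega^2_{E/k}$. Restricting to $0$, we find $c'^*\eta_i=\eta_i$. Hence $c^*\xi_i=\xi_i$ for all $i$. Thus $c^*$ is the natural inclusion on $E_0$, and therefore on its purely inseparable extension $E$.
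\end{proof}

The following lemma is known \cite{Ma}. We recall the proof because our residue fields are imperfect.

\begin{lem}\label{specR}
Let $R$ be a discrete valuation ring with fraction field $F$ and residue field $m$, and let $\XX$ be a proper $R$-scheme. The reduction map $\XX(F)\to\XX(m)$ preserves $R$-equivalence.
\end{lem}

\begin{proof}
A morphism $\PP^1_F\to\XX$ extends to a scheme $W$ obtained from $\PP^1_R$ by successively blowing up closed points of the special fibre. It suffices to see that any two $m$-points of $W_m$ are joined by a chain of closed subschemes isomorphic to $\PP^1_m$ and meeting at $m$-points. This holds on $\PP^1_m$. Under a blow-up, each member of a chain is isomorphic to its strict transform. If the centre is not an $m$-point, the exceptional curve has no $m$-point. If it is an $m$-point, the exceptional curve is a $\PP^1_m$, which we insert in the chain where needed.
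\end{proof}

\begin{theo}\label{residue}
Let $A$ be a discrete valuation ring with fraction field $K$ and residue field $k$. Let $\XX$ be a proper flat $A$-scheme with geometrically integral fibres, whose special fibre $X_0$ has function field $E$. Let $X$ be the generic fibre, and let $v$ be the valuation of $K(X)$ defined by $X_0$.

If $X$ is a stable retract of a $K$-variety $Y$ of dimension $3$, there is a $K$-embedding $K(Y)\subset K(X)$ such that the restriction of $v$ to $K(Y)$ has residue field $E$.
\end{theo}

Note that a uniformizer of $A$ is a uniformizer for $v$, because $X_0$ is reduced.

\begin{proof}
Let $(f_1,f_2):U\to V\subset Y\times\A^n$ and $g:V\to X$ be a retraction, and let $\delta\in X(K(X))$ be the generic point. Let $F\subset K(X)$ be the function field of the closure of $f_1(U)$, so that $f_1(\delta)\in Y(F)$. Choose $s\in K^n$ such that $(f_1(\delta),s)$ lies in $V$, and put
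$$P=g(f_1(\delta),s)\in X(F).$$
Apply $g$ to a line joining $(f_1(\delta),f_2(\delta))$ to $(f_1(\delta),s)$. Since $X$ is proper, this shows that $\delta$ and $P$ are $R$-equivalent in $X(K(X))$.

We apply Lemma \ref{specR} over the valuation ring of $v$. The reduction of $\delta$ is $\delta_0$. By Lemma \ref{isolated}, the reduction of $P$ is also $\delta_0$. But the reduction of $P$ is defined over the residue field of $F$. That residue field is therefore $E$. It follows that $F$ has transcendence degree $3$ over $K$, so that $F=K(Y)$.
\end{proof}

\section{Reduction of conics and of del Pezzo surfaces}

In this section $F$ is a field of characteristic zero with a discrete valuation $v:F^\times\to\Z$. We are given a subfield $K$ with residue field $k$, and an element $\varpi\in K$ with $v(\varpi)=1$. All the subfields of $F$ which we consider contain $K$.

We call $a\in F$ \emph{integral} if $v(a)\geq0$, and then write $\wt a$ for its residue. For a $K$-subspace $B\subset F$, we write $\wt B$ for the set of residues of integral elements of $B$. If $B$ is a field, this is its residue field. For subfields $L\subset M$, the transcendence degree of $\wt M/\wt L$ is at most that of $M/L$.

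\begin{defi}
An extension of $k$ is \emph{of conic type} if it is the function field of an integral conic in $\PP^2_m$, possibly not smooth, for some subfield $m\supset k$. This includes the fields $m(w)$ with $w$ transcendental over $m$.

It is \emph{of Weierstrass type} if it can be written $\ell(w,x,y)$, where $\ell\supset k$ is a subfield, $w$ and $x$ are algebraically independent over $\ell$, and
\begin{equation}\label{W}
y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6
\end{equation}
with $a_i\in\ell[w]$ of degree at most $i$.
\end{defi}

The first lemma is a version of Ohm's ruled residue theorem \cite{Oh} which keeps track of degrees. The proof uses MacLane's expansions \cite{ML}.

\begin{lem}\label{key}
Let $L\subset F$ be a subfield and let $u\in F$ be transcendental over $L$. Assume that $\wt{L(u)}$ is transcendental over $\wt L$. Among the integral elements of $L[u]$ whose residue is transcendental over $\wt L$, let $\phi$ be one of minimal degree $d$, and put $w=\wt\phi$. Let $P_n\subset L[u]$ be the space of polynomials of degree $<n$.

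Then $\ell=\wt{P_d}$ is a field, algebraic over $\wt L$, and $\wt{L(u)}=\ell(w)$. For $j\geq1$, the set $\wt{P_{jd}}$ consists of the polynomials in $\ell[w]$ of degree $<j$.
\end{lem}

\begin{proof}
Multiplying by powers of $\varpi$, we can write every element of $L(u)$ of valuation $0$ as a quotient of two polynomials of valuation $0$. Thus $\wt{L(u)}$ is the fraction field of $\wt{L[u]}$, and $\phi$ exists.

By minimality of $d$, the elements of $\ell$ are algebraic over $\wt L$. Since $w$ is transcendental, we get
\begin{equation}\label{gauss}
v\Bigl(\sum c_i\phi^i\Bigr)=\min_i v(c_i)\qquad\text{for } c_i\in P_d.
\end{equation}
Hence $\wt{P_{jd}}=\bigoplus_{i<j}\ell w^i$, and the ring $\wt{L[u]}$ is $\bigoplus_i\ell w^i$. The elements of this ring which are algebraic over $\wt L$ are exactly those of $\ell$. So $\ell$ is a ring, and it is a field because it is algebraic over $\wt L$.
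\end{proof}

\begin{lem}\label{double}
Suppose that $F=N(y)$ is a quadratic extension of a subfield $N$. Let $B_1,B_2\subset N$ be $K$-subspaces with $B_1B_1\subset B_2$ and $y^2\in B_2$. Assume that every $\tau\in\wt N$ with $\tau^2\in\wt{B_2}$ lies in $\wt{B_1}$.

If $\wt F\neq\wt N$, there are $n\in\Z$ and $t\in B_1$ such that $y'=\varpi^n(y-t)$ satisfies an equation
$$y'^2+by'=c,\qquad b\in B_1,\quad c\in B_2,$$
which has integral coefficients and irreducible reduction. In particular $\wt F=\wt N(\wt{y'})$.
\end{lem}

\begin{proof}
For any $n$ and $t$, the minimal equation of $y'$ over $N$ has this shape, with $b=2\varpi^nt$ and $c=\varpi^{2n}(y^2-t^2)$. It is integral for $t=0$ and $n$ large. Its discriminant is $4\varpi^{2n}y^2\neq 0$. We may therefore choose an integral equation with $n$ minimal.

If the reduction has two distinct roots in $\wt N$, then $\wt F=\wt N$ by Hensel's lemma. Suppose that it has a double root $\tau\in\wt N$. Then $\tau^2=\wt c$, so $\tau$ lifts to $B_1$. After subtracting such a lift from $y'$, we have $v(b)\geq1$ and $v(y')\geq1$, hence $v(c)\geq2$. Then the equation of $y'/\varpi$ is integral, contrary to the choice of $n$.
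\end{proof}

In residue characteristic different from $2$, more precise versions of the next proposition are given in \cite{GB,BGM}.

\begin{prop}\label{curves}
Suppose that $F=M(x,y)$, where $x$ is transcendental over $M$ and $y^2=f(x)$, with $f\in M[x]$ separable. Assume that $\wt F$ is transcendental over $\wt M$.

(i) If $\deg f=2$, then $\wt F$ is of conic type.

(ii) Suppose that $f$ is monic of degree $3$ and that $\wt F$ is not of conic type. Then there are $e\in\Z$ and $r,s,t\in M$ such that
$$x'=\varpi^{2e}x-r,\qquad y'=\varpi^{3e}y-sx-t$$
are integral and satisfy an equation of the form \eqref{W} with integral coefficients in $M$. Moreover $\wt F=\wt M(\wt{x'},\wt{y'})$.
\end{prop}

\begin{proof}
In both cases, assume that $\wt F$ is not of conic type. Apply Lemma \ref{key} to the extension $N=M(x)$ of $M$. We get $\wt N=\ell(w)$, so $\wt F\neq\wt N$.

If $d\geq2$, apply Lemma \ref{double} with $B_1=P_d$ and $B_2=P_{2d}$. Here $\wt{B_1}=\ell$ and $\wt{B_2}=\ell+\ell w$. The reduced equation is that of a conic over $\ell$, which is excluded.

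Thus $d=1$ and $\ell=\wt M$. We may take $\phi=\varpi^jx-r$ with $r\in M$. Apply Lemma \ref{double} with $B_1=P_2$ and $B_2=P_4$. In the reduced equation we have $\deg\wt b\leq1$ and $\deg\wt c\leq3$. It is the equation of a conic unless $\deg\wt c=3$. Now $c$ differs from $\varpi^{2n}f$ by a polynomial of degree at most $2$, so $f$ has degree $3$. This proves (i).

In case (ii), the coefficient of $\phi^3$ in $c$ is $\varpi^{2n-3j}$, and it must be a unit. Hence $(j,n)=(2e,3e)$ for some $e$. We take $x'=\phi$. The coefficients of $b$ and $c$, as polynomials in $x'$, are integral by \eqref{gauss}.
\end{proof}

We now turn to del Pezzo surfaces of degree $1$. The point is that the change of coordinates in (ii) can be made without losing the bounds on the degrees of the coefficients.

\begin{prop}\label{surfaces}
Suppose that $F=L(u,x,y)$, where $u$ and $x$ are algebraically independent over $L$ and
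$$y^2=x^3+a_4x+a_6,\qquad a_i\in L[u],\quad \deg a_i\leq i,$$
with non-zero discriminant. If $\wt F$ has transcendence degree $2$ over $\wt L$, then $\wt F$ is of conic type or of Weierstrass type.
\end{prop}

\begin{proof}
Put $M=L(u)$. Both $\wt M/\wt L$ and $\wt F/\wt M$ are transcendental. Lemma \ref{key} gives an integer $d$ and an equality $\wt M=\ell(w)$. For $i\geq1$ put
$$A_i=P_{i+1}\ \text{ if } d=1,\qquad A_i=P_{id}\ \text{ if } d\geq2.$$
Then $A_i$ contains all polynomials of degree at most $i$, and $A_iA_j\subset A_{i+j}$. The set $\wt{A_i}$ consists of the polynomials in $\ell[w]$ of degree $\leq i$ if $d=1$, and of degree $<i$ if $d\geq2$. In both cases,
\begin{equation}\label{roots}
\tau\in\wt M,\quad \tau^2\in\wt{A_{2i}}\quad\Longrightarrow\quad\tau\in\wt{A_i}.
\end{equation}

Assume that $\wt F$ is not of conic type, and fix $x',y'$ as in Proposition \ref{curves} (ii). Consider the pairs $(x,y)$ of elements of $F$ which satisfy an equation \eqref{W} with $a_i\in A_i$, and for which
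$$x'=x-r,\qquad y'=y-sx-t\qquad\text{with } r,s,t\in M.$$
The original pair, multiplied by $(\varpi^{2e},\varpi^{3e})$, is one of them. If $(x,y)$ is such a pair, so is
\begin{equation}\label{change}
(x-r_0,\ y-s_0x-t_0)\qquad\text{for } s_0\in A_1,\ r_0\in A_2,\ t_0\in A_3.
\end{equation}
Indeed the new $a_i$ is a weighted homogeneous polynomial of weight $i$ in $s_0,r_0,t_0$ and the old coefficients.

Put $\mu=\min\{v(s),v(r)/2,v(t)/3\}$, and suppose that $\mu<0$. For $a\in M$ with $v(a)\geq i\mu$, let $[a]_i\in\wt M$ be the residue of $\varpi^{-i\mu}a$ if $i\mu$ is an integer, and $0$ otherwise. These symbols are additive, and $[ab]_{i+j}=[a]_i[b]_j$. Put $\sigma=[s]_1$, $\rho=[r]_2$ and $\tau=[t]_3$.

The equation of $(x,y)$ is obtained by substitution in the equation of $(x',y')$. The coefficients $a_i'$ of the latter are integral, so $[a'_i]_i=0$. Hence $v(a_i)\geq i\mu$, and the $[a_i]_i$ are the coefficients of the equation $(y-\sigma x-\tau)^2=(x-\rho)^3$. In characteristic $2$ this gives
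$$[a_4]_4=\rho^2,\qquad [a_2]_2=\rho+\sigma^2,\qquad [a_6]_6=\rho^3+\tau^2.$$
Since $[a_i]_i\in\wt{A_i}$, three applications of \eqref{roots} give $\rho\in\wt{A_2}$, $\sigma\in\wt{A_1}$ and $\tau\in\wt{A_3}$. We can thus choose $s_0,r_0,t_0$ in \eqref{change} with
$$v(s-s_0)>\mu,\qquad v(r-r_0)>2\mu,\qquad v(t-t_0)>3\mu.$$
For the new pair, $(s,r,t)$ becomes $(s-s_0,\ r-r_0,\ t-t_0+(s-s_0)r_0)$. So $\mu$ increases, by at least $1/6$.

After finitely many steps $r,s,t$ are integral. Then $x,y$ and the $a_i$ are integral, $\wt F=\ell(w,\wt x,\wt y)$, and $\wt{a_i}\in\wt{A_i}$ has degree at most $i$.
\end{proof}

\section{Fibrations of the special fibre}

We return to the field $E$ of \S 1. Its subfields containing $k$ are finitely generated over $k$. As $k$ is perfect, a regular scheme of finite type over such a subfield has a locally free sheaf of differentials over $k$.

For inseparable covers in odd characteristic, conic bundle structures are studied in \cite{K95,CCJS,Fi}. In characteristic $2$ we must also allow conics which are regular but nowhere smooth.

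\begin{prop}\label{noconic}
The field $E$ is not of conic type.
\end{prop}

\begin{proof}
Suppose first that $E=m(w)$, with $w$ transcendental over $m\supset k$. By \eqref{P1}, the $\eta_i$ lie in $\Omega^2_{m/k}$, which has dimension $1$ over $m$. Then all the $\xi_i$ lie in $m$. This is absurd, as they generate a field of transcendence degree $3$.

Now suppose that $E$ is the function field of an integral conic $C\subset\PP^2_m$. If $C$ is not regular, its normalization has $\chi(\OO)\geq2$, so $m$ is not algebraically closed in $E$. As $E$ is quadratic over a field $m(w)$, we then have $E=m'(w)$ for a quadratic extension $m'/m$. This has just been excluded. So $C$ is regular. It has no $m$-point, since otherwise $C\simeq\PP^1_m$.

Some $\xi_i$ is transcendental over $m$, hence has a pole $P\in C$. Since $\eta_i=\xi_i\eta_0$ is regular, $\eta_0$ vanishes at $P$. We have $\deg P\geq2$, so $\OO_C(P)\otimes\OO_C(-1)$ has a non-zero section by Riemann--Roch. Therefore
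$$H^0\bigl(C,\Omega^2_{C/k}(-1)\bigr)\neq0.$$
By adjunction, $\Omega^3_{C/k}\simeq\OO_C(-1)$. Hence
$$\Omega^2_{C/k}(-1)\simeq T_{C/k}(-2)\subset \OO_C(-2)^{\oplus2}\oplus T_{\PP^2_m/m}(-2)|_C.$$
The last sheaf has no non-zero section, because $H^0(\PP^2,T(-2))$ and $H^1(\PP^2,T(-4))$ vanish. This is a contradiction.
\end{proof}

\begin{prop}\label{noW}
The field $E$ is not of Weierstrass type.
\end{prop}

\begin{proof}
Suppose that $E=\ell(w,x,y)$, with an equation \eqref{W} in which $\deg a_i\leq i$. The field $\ell$ is the function field of a smooth projective curve $\Gamma$ over $k$.

\smallskip
\emph{Step 1: we have $a_1=a_3=0$ and $E_0=\ell(w,x)$.}

Put $m=\ell(w)$, and let $C\subset\PP^2_m$ be the cubic \eqref{W}. It is geometrically integral and has a smooth $m$-point. If it were not regular, its normalization would be $\PP^1_m$, contrary to Proposition \ref{noconic}. So $C$ is regular. By adjunction, $\Omega^3_{C/k}$ has a nowhere vanishing section $\omega$.

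Write $\eta_i$ as the contraction of $\omega$ with a global vector field $D_i\in H^0(C,T_{C/k})$. Then $D_i=\xi_iD_0$. The derivation $D_0$ spans the kernel of the $2$-form $\eta_0$. By Proposition \ref{forms} (ii) it is proportional to $\partial/\partial z$, so its field of constants is $E_0$.

For $a\in m$, the functions $D_i(a)=\xi_iD_0(a)$ lie in $H^0(C,\OO_C)=m$. Since some $\xi_i$ is not in $m$, we get $D_0(a)=0$. The $D_i$ are thus global vector fields on $C$ over $m$, and they are not all proportional over $m$. So $C$ is not smooth over $m$.

If $a_1=0$ and $a_3\neq0$, the cubic is smooth. If $a_1\neq0$, its non-smooth point is given by $x=a_3/a_1$ and $y=(x^2+a_4)/a_1$. This point is rational, so $C$ would not be regular. Hence $a_1=a_3=0$, and the equation reads
$$y^2=f,\qquad f=x^3+a_2x^2+a_4x+a_6.$$
Applying $D_0$ gives $(x^2+a_4)D_0(x)=0$. Thus $m(x)\subset E_0$, and both fields have index $2$ in $E$.

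\smallskip
\emph{Step 2: the $\xi_i$ are ratios of forms of degree $2$ on $\PP(1,1,2)_\ell$.}

Let $S=\PP(1,1,2)_\ell$, with affine coordinates $w$ and $x$ of weights $1$ and $2$, and let $U$ be its smooth locus. We have $\Omega^3_{U/k}\simeq\OO_U(-4)$. By the degree bounds, $f$ is a section of $\OO_U(6)$, and $df$ is a section of $\Omega^1_{U/k}(6)$.

The kernel of $\Omega^2_{E_0/k}\to\Omega^2_{E/k}$ is $df\wedge\Omega^1_{E_0/k}$. Choose a preimage $\beta_i\in\Omega^2_{E_0/k}$ of $\eta_i$. Then
$$h_i=\beta_i\wedge df$$
is a non-zero rational section of $\Omega^3_{U/k}(6)\simeq\OO_U(2)$. It does not depend on the choice of $\beta_i$, and $h_i=\xi_ih_0$. We claim that $h_i$ is regular.

Let $R$ be the local ring of $U$ at a point of codimension $1$, and trivialize $\OO_U(3)$ there. The integral closure of $R$ in $E$ is a discrete valuation ring $R'=R\oplus Ry_1$, with $y_1^2=f_1\in R$. The module
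$$\Omega^1_{R'/k}=\bigl(R'\otimes_R(\Omega^1_{R/k}/R\,df_1)\bigr)\oplus R'dy_1$$
is free, so $df_1$ is part of a basis $df_1,\theta_1,\theta_2$ of $\Omega^1_{R/k}$. We may take $\beta_i=e_i\,\theta_1\wedge\theta_2$ with $e_i\in E_0$. As $\eta_i$ is regular on $R'$, we have $e_i\in R$. Finally $y=a+cy_1$ with $a,c\in R$, so $df=c^2df_1$. This proves the claim.

\smallskip
\emph{Step 3: the cone $S$ is the generic member of a pencil of hyperplane sections of $Q$.}

The $h_i$ define a rational map $S\dashrightarrow Q_\ell$. It is birational onto its image, since the $\xi_i$ generate $E_0$. A smooth quadric threefold contains no plane. Hence the $h_i$ span the $4$-dimensional space $H^0(U,\OO_U(2))$, and they embed $S$ as a quadric cone in a hyperplane $H\subset\PP^4_\ell$. Thus $S=Q_\ell\cap H$, and the projection $\psi:S\to Q$ induces the identity of $E_0$.

The hyperplane $H$ defines a morphism from $\Gamma$ to the dual projective space. Let $n$ be the degree of the pull-back of $\OO(1)$. The members of this family which pass through the generic point of $Q$ form a divisor of degree $n$ on $\Gamma_{E_0}$. This divisor contains no point of $\Gamma(k)$, because $Q$ spans $\PP^4$. It is therefore the generic fibre of $\psi$, and $n=1$. So $\ell=k(t)$, and $H$ has an equation $l_1=tl_0$, where $l_0,l_1$ are independent linear forms over $k$.

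\smallskip
\emph{Step 4: conclusion.}

The non-zero sections $df$ of $\Omega^1_{U/k}(6)$ and $\psi^*dG$ of $\Omega^1_{U/k}(8)$ are proportional, as each spans the kernel of $\Omega^1_{E_0/k}\to\Omega^1_{E/k}$. Their ratio is a rational section of $\OO_U(-2)$, and so has a pole. Hence $\psi^*dG$ vanishes along a curve of $U$.

Let $\Pi$ be the plane $l_0=l_1=0$. Away from $\Pi$, the local rings of $S$ are local rings of $Q$, and $dG$ vanishes along no divisor of $Q$. So the curve just found is dense in $\Lambda_\ell$, for some irreducible component $\Lambda$ of the conic $\Pi\cap Q$.

Let $p\in\Lambda(k)$ be general. By condition (a), $dG$ is non-zero at $p$. Its kernel is a $2$-dimensional subspace of $T_pQ$ defined over $k$. Since $dG$ vanishes on $T_pS$, this kernel becomes equal to $T_pS\subset T_pH$ over $\ell$. As $t$ is transcendental over $k$, a $k$-subspace contained in $T_pH$ is contained in $T_p\Pi$. Hence
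$$T_p\Pi=\ker (dG)_p\subset T_pQ.$$
The conic $\Pi\cap Q$ is thus singular at the general point of $\Lambda$, so it is the double line $2\Lambda$. Moreover $dG$ vanishes on $T_p\Pi$ for general $p\in\Lambda$, hence for all $p\in\Lambda$. This contradicts condition (b).
\end{proof}

\section{Application to quartic threefolds}

\begin{lem}\label{models}
Let $Y$ be a rationally fibred threefold over an algebraically closed field of characteristic zero. Its function field has one of the following forms:

(I) $M(x,y)$ with $y^2=ax^2+b$, where $M$ is the function field of a surface and $a,b\in M^\times$;

(II) $L(u,x,y)$ as in Proposition \ref{surfaces}, where $L$ is the function field of a curve.
\end{lem}

\begin{proof}
A fibration in rational curves gives (I). Otherwise the function field is that of a smooth projective geometrically rational surface $S$ over the function field $L$ of a curve. By \cite{Is}, we may assume that $S$ is a conic bundle over a curve, which again gives (I), or a del Pezzo surface of some degree $d$.

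In the latter case $S(L)$ is Zariski dense in $S$. Indeed it is non-empty by the theorem of Manin and Colliot-Th\'el\`ene, and then dense by that of Koll\'ar, Miyaoka and Mori (see \cite[\S IV.6]{K96}). Blowing up $d-1$ rational points in general position, we obtain a del Pezzo surface of degree $1$. This is a sextic in $\PP(1,1,2,3)_L$ \cite[\S III.3]{K96}. Completing the square and the cube gives (II).
\end{proof}

\begin{theo}\label{principal}
Let $A$ be a complete discrete valuation ring with residue field $k$ and with fraction field $K$ of characteristic zero. Let $\XX$ be a proper flat $A$-scheme with geometrically integral fibres. Assume that the special fibre is birational to the threefold $Z$ attached to an admissible pair.

Then the geometric generic fibre $\XX_{\overline K}$ is not a stable retract of any rationally fibred threefold over $\overline K$.
\end{theo}

\begin{proof}
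Suppose that it is a stable retract of such a threefold $Y$. The integral closure of $A$ in a finite extension of $K$ is a complete discrete valuation ring with residue field $k$, and base change to it does not alter the special fibre. We may thus assume that $Y$, the retraction and the presentation given by Lemma \ref{models} are all defined over $K$.

By Theorem \ref{residue}, the field $F=K(Y)$ has a discrete valuation with a uniformizer in $K$ and with residue field $\wt F=E$. In case (I), the field $\wt M$ has transcendence degree at most $2$ over $k$, so $E$ is of conic type by Proposition \ref{curves} (i). In case (II), the field $\wt L$ has transcendence degree at most $1$ over $k$, so $E$ is of conic type or of Weierstrass type by Proposition \ref{surfaces}. This contradicts Propositions \ref{noconic} and \ref{noW}.
\end{proof}

\begin{theo}\label{quartics}
Let $X\subset\PP^4_\C$ be a quartic whose coefficients are algebraically independent over $\Q$. Then $X$ is not a stable retract of any rationally fibred threefold. In particular, a very general quartic threefold is not stably birational to any threefold which is a conic bundle or a del Pezzo fibration.
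\end{theo}

\begin{proof}
Let $W(k)$ be the ring of Witt vectors, let $A=W(k)[\pi]$ with $\pi^2=-2$, and let $K$ be the fraction field of $A$. Lift an admissible pair to forms $q,G$ with coefficients in $W(k)$. Let $\XX\subset\PP(1,1,1,1,1,2)_A$ be defined by
$$q=\pi z,\qquad z^2=G.$$
It is a complete intersection contained in the smooth locus, with fibres of dimension $3$. So it is flat over $A$. Its special fibre is $Z$. Its generic fibre, which is therefore geometrically integral, is the quartic $q^2+2G=0$. Theorem \ref{principal} applies to this quartic.

Residue classes in $W(k)$ are uncountable. We can thus choose the lift $G$ so that the coefficients of $q^2+2G$ are algebraically independent over $\Q$. The field $\overline K$ has the cardinality of the continuum, so there is an isomorphism $\overline K\simeq\C$ which takes these coefficients to those of $X$.
\end{proof}

\begin{theo}\label{overQ}
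Put $q=\sum_{i\in\Z/5}x_ix_{i+2}$ and $G=\sum_{i\in\Z/5}x_i^3x_{i+1}$. Let $X\subset\PP^4_\C$ be defined by a quartic form with integer coefficients which is congruent to $q^2+2G$ modulo $4$. Then $X$ is not a stable retract of any rationally fibred complex threefold. This applies to the quartic \eqref{example}, which is smooth.
\end{theo}

\begin{proof}
The form is $q^2+2G'$ with $G'\equiv G \pmod 2$. The reduction of $(q,G')$ is admissible by Proposition \ref{explicit}. We argue as in the previous proof, using any isomorphism $\overline K\simeq\C$. The form $2G-3q^2$ lies in the given class. Modulo $3$ its partial derivatives are the $2x_i^3$, so it defines a smooth quartic.
\end{proof}

\begin{cor}\label{mfs}
Let $X\subset\PP^4_\C$ be a very general quartic, and let $Y$ be a threefold stably birational to $X$.

(i) Every Mori fibre space birational to $Y$ is a terminal Fano threefold of Picard number one. The threefolds $Y$ form a birationally bounded family.

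(ii) Suppose that $Y$ is a smooth Mori fibre space. Then either $Y\simeq X$, or $Y$ is a sextic double solid whose intermediate Jacobian is not simple.
\end{cor}

\begin{proof}
The threefold $Y$ is rationally connected, hence birational to a Mori fibre space. By Theorem \ref{quartics}, the base of any such fibre space is a point. Terminal $\Q$-factorial Fano threefolds of Picard number one are bounded \cite{Ka}. This gives (i).

In (ii), $Y$ is a smooth Fano threefold of Picard number one. Voisin \cite[Proposition 1.6 and Theorem 2.7]{V26} shows that there is a non-zero homomorphism of intermediate Jacobians $J(X)\to J(Y)$. Since $J(X)$ is simple of dimension $30$, we get $h^{1,2}(Y)\geq30$. By the classification \cite{IP}, $Y$ is a quartic or a double cover of a quadric, with $h^{1,2}=30$, or a sextic double solid, with $h^{1,2}=52$.

In the last case $J(Y)$ is not simple. If $Y$ is a quartic, then $Y\simeq X$ by \cite[Theorem 1.3]{V26}. Finally, double quadrics have $44$ moduli, while the intermediate Jacobians of quartics have $45$. As isogeny classes are countable, $J(X)$ is not isogenous to the intermediate Jacobian of a double quadric.
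\end{proof}

\begin{rema}\label{sextic}
Lifting the equations of $Z$ directly, we see that Theorem \ref{principal} applies to a very general double cover of a quadric threefold branched along a quartic section.

It also applies to a very general sextic double solid. Indeed $dG$ has a zero, since $c_3(\Omega^1_Q(4))$ has degree $60$. Put this zero at $(1:0:0:0:0)$, and write $q=x_0x_1+q_2(x_2,x_3,x_4)$. Modulo squares and multiples of $q$, we then have $G=x_0^2G_2+x_0G_3+G_4$, with $G_j\in k[x_1,\dots,x_4]$ of degree $j$. Eliminating $x_0$ shows that $Z$ is birational to the sextic double solid
$$z^2=q_2^2G_2+x_1q_2G_3+x_1^2G_4,$$
which can be lifted with algebraically independent coefficients.

Thus some smooth sextic double solids have a valuation with the same residue field $E$ as our quartics. The exception in Corollary \ref{mfs} (ii) therefore cannot be removed by comparing these residue fields.
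\end{rema}

\appendix

\section{Resolution of the inseparable double quadric}

Since $Q$ is smooth and the characteristic is $2$, the polar form of $q$ has a one-dimensional radical. It is spanned by a vector $\nu$ with $q(\nu)\neq0$. The derivative $\partial_\nu q$ vanishes identically.

Suppose that $\Pi\cap Q=2\Lambda$. Then $\Pi$ is orthogonal to $\Lambda$, so it is the plane spanned by $\Lambda$ and $\nu$. If condition (b) of Definition \ref{admissible} fails for $\Pi$, the cubic form $\partial_\nu G$ vanishes on $\Lambda$.

\begin{lem}\label{general}
For given $q$ and general $G$, the pair $(q,G)$ is admissible.
\end{lem}

\begin{proof}
Quartic forms generate the $2$-jets at every point $p\in Q$. So the vanishing of $dG$ at $p$ imposes $3$ independent linear conditions on $G$, and its vanishing to order at least two imposes $6$. As $\dim Q=3$, condition (a) holds for general $G$. The vanishing of $\partial_\nu G$ on a line $\Lambda\subset Q$ imposes $4$ independent conditions. The lines of $Q$ form a family of dimension $3$, so (b) holds for general $G$.
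\end{proof}

\begin{proof}[Proof of Proposition \ref{forms}]
The variety $Z$ is smooth away from the zeros of $dG$. On its smooth locus, $\omega_Z\simeq\OO(-1)$, and $\partial/\partial z$ is a section of $T_Z(-2)$. Contraction gives an injective map $\OO(1)\to\Omega^2_Z$ on that locus. Let $\eta_i$ be the image of $x_i$. Then (i) holds.

Let $u_1,u_2,u_3$ be local coordinates on $Q$, let $z^2=g$ be the local equation of $Z$, and put $g_j=\partial g/\partial u_j$. The $\eta_i$ are products of regular functions on $Q$ with the form
$$\eta=\frac{du_2\wedge du_3}{g_1}=\frac{du_1\wedge du_3}{g_2}=\frac{du_1\wedge du_2}{g_3},$$
where an expression with zero denominator is omitted. This gives (ii).

At a zero of $dG$, condition (a) says that the quadratic part of $g$ has a non-zero polar form. By the splitting lemma, there are formal coordinates in which $g=u_1u_2+h(u_3)$. The terms of even degree of $h$ form a square, which we absorb in $z$. As the zero is isolated, we obtain
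$$z^2=u_1u_2+h(u_3),\qquad \eta=\frac{du_1\wedge du_3}{u_1},$$
with $h$ of odd order $2r+1\geq3$.

Blow up the singular point. Three charts suffice. In the chart $(z,u_2,u_3)=u_1(z',u_2',u_3')$, the equation is $z'^2=u_2'+h(u_1u_3')/u_1^2$. This chart is smooth, and $\eta=du_1\wedge du_3'$ is regular on it. The chart of $u_2$ is symmetric. In the chart $(z,u_1,u_2)=u_3(z',u_1',u_2')$ we get
$$z'^2=u_1'u_2'+h(u_3)/u_3^2,\qquad \eta=\frac{du'_1\wedge du_3}{u'_1}.$$
This is the initial situation with $r$ replaced by $r-1$. After $r$ blow-ups the threefold is smooth, and the three expressions above show that $\eta$ is regular. This proves (iii).
\end{proof}

\section{A computation over $\F_{32}$}

\begin{prop}\label{explicit}
The pair $q=\sum_{i\in\Z/5}x_ix_{i+2}$, $G=\sum_{i\in\Z/5}x_i^3x_{i+1}$ is admissible.
\end{prop}

\begin{proof}
Write $\partial_i=\partial/\partial x_i$ and $\nabla=(\partial_i)_i$. We have
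$$\partial_iq=x_{i+2}+x_{i+3},\qquad \partial_iG=x_i^2x_{i+1}+x_{i-1}^3.$$
So $\nu=(1,1,1,1,1)$ spans the radical. Since $q(\nu)=1$, the quadric $Q$ is smooth. Put $c=\partial_\nu G$. Then $\partial_ic=x_{i-1}^2+x_i^2$.

\smallskip
\emph{Finiteness of the zeros of $dG$.} On the zero locus we have $\nabla G=\lambda\nabla q$, where $\lambda$ is a section of $\OO(2)$. If this locus contains a curve, then $\lambda$ vanishes somewhere, so $\nabla G=0$ at a point of $Q$. At such a point $x_i=0$ implies $x_{i-1}=0$, so no coordinate vanishes. The five monomials of $G$ are then equal, and we may assume that they equal $1$. Thus $x_{i+1}=x_i^{-3}$ and $x_i^{244}=1$, so the $x_i$ are $61$st roots of unity. Now $2$ is a primitive root modulo $61$, so $1+T+\dots+T^{60}$ is irreducible over $\F_2$. Hence a sum of five $61$st roots of unity is never zero. This contradicts $q=0$.

\smallskip
\emph{Special points.} Call a point of $Q$ special if $\nabla c$ and $\nabla q$ are linearly dependent there. Neither gradient vanishes on $Q$, so we may scale the coordinates to have $\nabla c=\nabla q$. This means that $e=x_i^2+x_{i+3}$ does not depend on $i$. Then $q(x)^2=q(x)+e^2$, whence $e=0$. The special points are therefore
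$$p_a=(a^{4^i})_{i\in\Z/5},\qquad a\in\F_{32}^\times,\quad \Tr(a^3)=0,$$
where $\Tr$ is the trace to $\F_2$.

Let $\alpha\in\F_{32}$ satisfy $\alpha^5=\alpha^2+1$. The non-zero elements of trace zero are the conjugates of $\alpha$, $\alpha^7$ and $\alpha^{15}$. So $p_a$ is special exactly when $a$ is conjugate to $\alpha^5$, $\alpha^{11}$ or $\alpha^{15}$. Since $q$ and $G$ are defined over $\F_2$, it is enough to consider these three values.

Put $\beta(a)=a^2+a^{16}$ and $\gamma(a)=a^6+a^{24}$. Then $\nabla q(p_a)=(\beta(a)^{4^i})_i$ and $\nabla G(p_a)=(\gamma(a)^{4^i})_i$, so that
$$\nabla q(p_a)\cdot p_b=\Tr(b\beta(a)),\qquad \nabla G(p_a)\cdot p_b=\Tr(b\gamma(a)).$$
In the following table, a second special point $p_b$ has been chosen for each $a$.
$$\begin{array}{c|cc|c|ccc}
a&\beta(a)&\gamma(a)&b&b\beta(a)&b\gamma(a)&a\gamma(b)\\ \hline
\alpha^{5}&\alpha^{30}&\alpha^{25}&\alpha^{20}&\alpha^{19}&\alpha^{14}&\alpha^{12}\\
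\alpha^{11}&\alpha^{8}&\alpha^{27}&\alpha^{20}&\alpha^{28}&\alpha^{16}&\alpha^{18}\\
\alpha^{15}&\alpha^{14}&\alpha^{4}&\alpha^{11}&\alpha^{25}&\alpha^{15}&\alpha^{11}
\end{array}$$
In each row $\gamma(a)/\beta(a)$ is different from its fourth power. So $\nabla G$ and $\nabla q$ are independent at every special point. The last three columns give
\begin{equation}\label{traces}
\nabla q(p_a)\cdot p_b=\nabla G(p_a)\cdot p_b=0,\qquad \nabla G(p_b)\cdot p_a=1.
\end{equation}

\smallskip
\emph{Condition (a).} Let $p$ be a zero of $dG$. We have just seen that $p$ is not special. Hence $c|_Q$ vanishes to order exactly one at $p$. As $c|_Q$ is obtained by contracting $dG$ with a local vector field, the same holds for $dG$.

\smallskip
\emph{Condition (b).} Suppose that it fails for $\Pi\cap Q=2\Lambda$. Then $c$ vanishes on $\Lambda$. We also have $\partial_\nu c=0$. So, for $p\in\Lambda$, both $\nabla c(p)$ and $\nabla q(p)$ lie in the $2$-dimensional space of linear forms vanishing on $\Pi$. Their determinant is a cubic form in $p$, and has a zero. Thus $\Lambda$ contains a special point $p_a$, and we may assume that $a$ is in the table.

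The plane $\Pi$ is cut out by the two independent linear forms $\nabla q(p_a)$ and $\nabla G(p_a)$. By \eqref{traces} it contains $p_b$, so $p_b\in\Lambda$. Then $\nabla G(p_b)$ vanishes on $\Pi$, and in particular at $p_a$. This contradicts \eqref{traces}.
\end{proof}

\end{document}
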